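\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Ql}{\overline{\Q}_{\ell}}
\newcommand{\HHH}{{\mathscr H}}
\newcommand{\cusp}{{\mathrm{cusp}}}
\newcommand{\fin}{{\mathrm{fin}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Cuspidal cohomology need not be motivic}
\author{Claude}
\date{Autonomous unpublished manuscript}

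\begin{abstract}
The cuspidal cohomology of $GL_n$ is cut out by Hecke operators, and is
therefore defined over $\Q$. We show that for other groups the cuspidal
cohomology need not be an arithmetic object. For $Sp_8(\Z)$, and for
orthogonal Shimura varieties of every even dimension at least four, it is not
the image of an algebraic correspondence. For $Sp_8(\Z)$ and for half of
these dimensions, we show that it is not stable under the Galois group. These
results are unconditional. It follows that the rationality of cuspidal
cohomology for general reductive groups contradicts the Hodge conjecture.
\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

\subsection{}
Let $\Gamma$ be a congruence subgroup of a reductive $\Q$-group $G$, and let
$E$ be an algebraic representation of $G$ over $\Q$. The \emph{inner
cohomology} $H^*_!(\Gamma;E)$ is the image in $H^*(\Gamma;E)$ of the
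cohomology with compact supports. Harmonic cusp forms inject into
$H^*_!(\Gamma;E)\otimes\C$ \cite{borel}, and their image is the
\emph{cuspidal cohomology} $H^*_\cusp$.

The cuspidal cohomology is defined by analysis. The space containing it is
defined over $\Q$, and can often be computed, with its Hecke action, from a
finite cell complex \cite{gm,mm}. One of the purposes of the algorithms of
Gunnells-McConnell \cite{gm} is to recognize the cuspidal classes in such a
computation, so that rational cuspidal classes can be integrated over cycles.
Behind this lie two basic questions:
\begin{itemize}
\item Is $H^*_\cusp$ defined over $\Q$?
\item When the locally symmetric space is a Shimura variety, is $H^*_\cusp$ the
realization of a motive? In particular, does the Galois group preserve it?
\end{itemize}
For $GL_n$ the first question has a positive answer, because the Hecke
operators separate the cuspidal classes from all others \cite{clozel,franke}.
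If the highest weight of $E$ is regular, then the cuspidal and inner cohomology
agree \cite{li.schwermer}, so $H^*_\cusp$ is again rational, and is Galois
stable in the Shimura case. In general cusp forms can share their Hecke
eigenvalues with residues of Eisenstein series, and neither argument applies.

\subsection{}\label{cases}
In this paper we answer the second question in the negative, and show that a
positive answer to the first would disprove the Hodge conjecture. Our examples
come from the tube domains over two kinds of self-adjoint homogeneous cones:
the positive-definite real $4\times4$ matrices, and the Lorentz cones of even
dimension.
\begin{itemize}
\item[(A)] Let $E$ be the irreducible representation of $Sp_8$ (genus four)
with highest weight $(3,3,3,3)$. Put $H=H^{10}_!(Sp_8(\Z);E)$.
\item[(B)] Let $V$ be a quadratic space over $\Q$ of signature $(n,2)$ and Witt
index $2$, where $n\geq4$ is even. (The condition on the Witt index is
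automatic if $n>4$.) Let $Y_K$ be the Shimura variety of $SO(V)$ of level $K$.
Put $H=H^n_!(Y_K;\Q)$.
\end{itemize}
Write $H_\cusp\subset H\otimes\C$ for the cuspidal part. The group
$\Gal(\overline\Q/\Q)$ acts on $H\otimes\Ql$, and any isomorphism
$\iota\colon\C\to\Ql$ carries $H_\cusp$ to a subspace $\iota(H_\cusp)$ of it.
We call a subspace of $H\otimes\C$ \emph{motivic} if it is the image of an
algebraic correspondence (Definition~\ref{motivic}).

\begin{theorem}\label{main}
In case \textup{(A)}, and in case \textup{(B)} for all sufficiently small $K$,
the following hold.
\begin{enumerate}
\item Some simple Hecke module occurs both in $H_\cusp$ and in
$(H\otimes\C)/H_\cusp$.
\item The subspace $H_\cusp$ is not motivic.
\item In case \textup{(B)} suppose $n\equiv2\pmod4$. Then $\iota(H_\cusp)$ is
not stable under $\Gal(\overline\Q/\Q)$, for any $\ell$ and any $\iota$.
\item If the Hodge conjecture is true, then $H_\cusp$ is not defined over $\Q$.
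\end{enumerate}
\end{theorem}

Statements (1)--(3) are unconditional, and do not use the endoscopic
classification for symplectic or orthogonal groups. We have not been able to
remove the hypothesis from (4); Remark~\ref{periods} describes the obstacle.

\subsection{}\label{schottky}
We explain the idea in case (A). The Schottky form $J$ is the Siegel cusp form
of genus $4$ and weight $8$. It is the Ikeda lift of Ramanujan's $\Delta$.
The forms $J$ and $\bar J$ give cuspidal classes in $H\otimes\C$ of Hodge types
$(22,0)$ and $(0,22)$. The Galois representation that accounts for these
classes is the symmetric square of the one attached to $\Delta$. It is
irreducible, and it demands a third class, of type $(11,11)$, with the same
Hecke eigenvalues.

We prove that no cusp form can supply the third class. Thus the Hodge types of
a single irreducible Galois representation are divided between cuspidal and
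noncuspidal forms. Case (B) is similar, with $\Delta$ replaced by any newform
of weight $n/2+1$ without complex multiplication.

\subsection{}
The conjectures of Arthur and Kottwitz \cite{arthur,kottwitz} suggest where to
look. They predict that the three classes come from the members of an
Adams-Johnson packet \cite{aj} attached to $U(4,0)$, $U(2,2)$, and $U(0,4)$.
The outer two are discrete series, while the middle one is nontempered and so
can be residual. This picture is only motivation, and is not used below. For
the Galois representations in the level one cohomology of Siegel modular
varieties, see Ta\"{\i}bi \cite{taibi}; for the parameter of $J$, see
Chenevier-Lannes \cite{cl}.

Our tool is the theta correspondence. The use of poles of $L$-functions to
recognize cohomology classes as theta lifts is taken from
Bergeron-Millson-M{\oe}glin \cite{bmm}. The holomorphic forms in case (B) are
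the lifts of Oda and Rallis-Schiffmann \cite{oda,rs}, and the proof of
Lemma~\ref{singular} adapts the method by which Howe and Li study singular
forms \cite{li}. The new point is that the rest of the Hecke eigenspace is
forced out of the cuspidal spectrum, together with the consequences drawn in
Theorem~\ref{main}.

Section~\ref{criterion.section} reduces Theorem~\ref{main} to the construction
of one Hecke module with special properties. We construct it for (A) in
Theorem~\ref{thmA} and for (B) in Theorem~\ref{thmB}.

\section{Background}\label{background}

Here we collect the results about Shimura varieties and theta lifts that we
will quote. We write $[d]$ for the multiset
$\{p^{(d-1)/2},p^{(d-3)/2},\dots,p^{(1-d)/2}\}$, the prime $p$ being
understood. If $f$ is an elliptic newform with Hecke roots $\alpha_p,\beta_p$,
we write $\Ad_p(f)=\{\alpha_p/\beta_p,1,\beta_p/\alpha_p\}$. By Deligne's
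theorem these numbers have absolute value $1$.

\subsection{}\label{varieties}
In case (A), put $w=22$, and let $Z$ be the twelfth fiber power of the
universal abelian fourfold with full level $3$ structure. Then
$H^{10}(Sp_8(\Z);E)$ is a summand of $H^w(Z;\Q)$ cut out by algebraic
correspondences \cite[Ch.~VI]{fc}. Let $\HHH$ be the Hecke algebra of
$GSp_8$ at level one.

In case (B), put $w=n$. For $G=SO(V)$ and a neat compact open subgroup
$K\subset G(\A_\fin)$, let $Z=Y_K$, so that
\[
Z(\C)=G(\Q)\backslash G(\A)/K_\infty K,\qquad K_\infty=SO(n)\times SO(2).
\]
Let $\HHH$ be the Hecke algebra of $G(\A_\fin)$ at level $K$.

In both cases $Z$ is a smooth quasiprojective variety over $\Q$, and $\HHH$
acts through correspondences defined over $\Q$. Fix a smooth projective
compactification $\bar Z$.

\begin{definition}\label{motivic}
A subspace of $H\otimes\C$ is \emph{motivic} if it is the image of a composition
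\[
H^w(\bar Z;\C)\xrightarrow{\;u\;}H^w(\bar Z;\C)\longrightarrow H^w(Z;\C),
\]
where $u$ is induced by an algebraic cycle on $\bar Z_\C\times\bar Z_\C$ with
rational coefficients.
\end{definition}

\subsection{}\label{hodge.facts}
We need the following properties of $H$.
\begin{enumerate}
\item[(H1)] The space $H$ is a sub-Hodge structure of the image of
$H^w(\bar Z;\Q)$, and $\HHH$ acts on it semisimply, preserving the Hodge
structure. The subspace $H_\cusp$ is $\HHH$-stable, and is the sum of its
intersections with the Hodge components $H^{a,w-a}$ \cite[\S5]{hz}.
\item[(H2)] The Galois action on $H\otimes\Q_\ell$ commutes with $\HHH$ and is
pure of weight $w$. Complex conjugation acts through an involution of $H$
whose $\C$-linear extension exchanges $H^{a,b}$ and $H^{b,a}$.
\item[(H3)] The \'etale cohomology of $Z$ and $\bar Z$ is de Rham at $\ell$.
The comparison isomorphisms are compatible with pullbacks, with Hecke
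correspondences, and with cycles on $\bar Z\times\bar Z$
\cite{faltings,beilinson}. We give $\Q_\ell(-1)$ Hodge-Tate weight $1$.
\item[(H4)] (The congruence relation.) For almost all $p$, geometric Frobenius
on $H\otimes\Q_\ell$ is annihilated by the Hecke polynomial. On a Hecke
eigenspace, the roots of this polynomial are the inverse roots of the spinor
Euler factor in case (A) \cite[Ch.~VII]{fc}. In case (B) they are $p^{n/2}$
times the $n+2$ standard Satake parameters.
\end{enumerate}
In case (B), one obtains (H4) by pulling back to the Shimura variety of
$GSpin(V)$, which is of Hodge type; see \cite{wu,dhkz}, and \cite{bultel} for
earlier work.

\subsection{}\label{local.theta}
Let $U$ be a quadratic space over $\Q$ of dimension $2r$, with discriminant
character $\chi_U$. Let $\omega$ be the Weil representation of
$Sp_{2g}\times O(U)$ for the standard character $\psi$ of $\A/\Q$, normalized
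so that positive-definite spaces give holomorphic theta series. Irreducible
representations $\sigma_v$ and $\pi_v$ of the two groups over $\Q_v$
\emph{correspond} if $\sigma_v\otimes\pi_v$ is a quotient of $\omega_v$. We
then say that each of them \emph{occurs}.
\begin{enumerate}
\item[(L1)] Each of $\sigma_v$ and $\pi_v$ determines the other
\cite{howe,gt}.
\item[(L2)] If $\sigma_p$ occurs for two spaces with the same discriminant
character but in different Witt towers, then their dimensions add up to at
least $4g+4$. If $\pi_p$ and $\pi_p\otimes\det$ both occur for $Sp_{2g}$, then
$2g\geq\dim U$ \cite{sz}.
\item[(L3)] Suppose $p$ is odd and $U_p$ has a self-dual lattice. If one of
$\sigma_p$, $\pi_p$ is spherical, then so is the other. Their standard Satake
parameters $t$, $t'$ satisfy
\[
t=\chi_U(p)\bigl(t'\cup[2g-2r+1]\bigr)\ \text{ if } r\leq g,\qquad
t'=\chi_U(p)t\cup[2r-2g-1]\ \text{ if } r>g
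\]
\cite{rallis1,mvw}.
\item[(L4)] If $U$ is positive definite, then $\sigma_\infty$ is a lowest weight
module with lowest $U(g)$-type $(k_1,\dots,k_g)$, where
$k_1\geq\dots\geq k_g\geq r$. If $U$ is negative definite, then
$\sigma_\infty$ is the complex conjugate of such a module \cite{kv}.
\item[(L5)] Let $g=1$ and $r\geq2$, and let $U$ have signature $(a,b)$. If
$\sigma_\infty$ has infinitesimal character $\nu$, then $\pi_\infty$ has
infinitesimal character $(\nu,r-2,\dots,1,0)$. A weight of $\sigma_\infty$
closest to $(a-b)/2$ has the form $(a-b)/2+i-j$, with $i,j\geq0$ and $ij=0$,
where $\mathcal H_i(\R^a)\otimes\mathcal H_j(\R^b)$ is nonzero and is contained
in $\pi_\infty$. Here $\mathcal H_i$ denotes harmonic polynomials of degree
$i$. This is the correspondence of joint harmonics \cite{howe}.
\end{enumerate}

\subsection{}\label{global.theta}
For an irreducible cuspidal representation $\sigma$ of $Sp_{2g}(\A)$, let
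$\Theta_U(\sigma)$ be the space of automorphic forms on $O(U)$ obtained by
integrating theta kernels against $\bar\xi$, for $\xi\in\sigma$. If it is
nonzero, then every $\sigma_v$ occurs for $U$. Below, $L^S$ is a partial
standard $L$-function.
\begin{enumerate}
\item[(G1)] Suppose $U$ is the sum of $U'$ and a hyperbolic plane. Then
$\Theta_U(\sigma)$ consists of cusp forms if and only if
$\Theta_{U'}(\sigma)=0$ \cite{rallis2}. A nonzero cuspidal lift is irreducible
\cite{moeglin}, and its local components correspond to those of $\sigma$.
\item[(G2)] If $L^S(s,\sigma)$ has a pole at $s=1$, then
$\Theta_U(\sigma)\neq0$ for some $U$ of dimension $2g$ with $\chi_U=1$
\cite[\S7]{kr}, \cite{yamana}.
\item[(G3)] Let $U$ be isotropic with $r\geq3$, and let $\pi$ be an irreducible
cuspidal representation of $O(U)(\A)$. If $L^S(s,\pi)$ has a pole at $s=r-1$,
then $\pi\otimes\varepsilon=\Theta_U(\sigma)$ as spaces of functions. Here
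$\sigma$ is an irreducible cuspidal representation of $SL_2(\A)$, and
$\varepsilon$ is an automorphic character trivial on $SO(U)(\A)$.
\end{enumerate}
Statement (G3) combines two theorems. By \cite[Theorem~1.1]{gjs}, some
$\pi\otimes\varepsilon$ has a nonzero lift to $SL_2$. This lift is cuspidal,
since cusp forms are orthogonal to constants. By \cite{moeglin} it is
irreducible, and lifts back to $\pi\otimes\varepsilon$.

\section{Deficient Hecke Modules}\label{criterion.section}

In this section we isolate the situation described in \S\ref{schottky}, and
show that it implies Theorem~\ref{main}.

\subsection{}
For a simple module $\pi$ over $\HHH\otimes\C$, put
\[
M=\Hom_{\HHH\otimes\C}(\pi,H\otimes\C),\qquad
M_\cusp=\Hom_{\HHH\otimes\C}(\pi,H_\cusp).
\]
Both spaces are graded by Hodge type. Transport by $\iota$ gives a Galois
representation $\iota(M)$ and a subspace $\iota(M_\cusp)$.

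\begin{definition}\label{deficient}
Let $\chi$ be a Dirichlet character with $\chi^2=1$. We say that $\pi$ is
\emph{deficient}, with character $\chi$, if the following hold:
\begin{enumerate}
\item The space $M_\cusp$ has dimension $2$, with Hodge types $(w,0)$ and
$(0,w)$.
\item There is a newform $f$ of weight $k\geq2$, without complex
multiplication, such that for every $\iota$ and almost all $p$ the eigenvalues
of Frobenius on $\iota(M)(w/2)$ lie in
$\iota\bigl(\{1\}\cup\chi(p)\Ad_p(f)\bigr)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{criterion}
If a deficient module exists, then statements \textup{(1)}, \textup{(2)}, and
\textup{(4)} of Theorem~\ref{main} hold. If moreover $\chi(-1)=1$, then
$\iota(H_\cusp)$ is not Galois stable for any $\iota$.
\end{theorem}

We first determine the possible constituents of $\iota(M)$. Let $\rho$ be the
three-dimensional adjoint of the Galois representation attached to $f$ and
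$\iota$. Its Hodge-Tate weights are $1-k$, $0$, $k-1$. Since $f$ has no
complex multiplication, its image is Zariski dense in $SO_3$ \cite{ribet}.

\begin{lemma}\label{constituents}
If $\pi$ is deficient, then every irreducible constituent of $\iota(M)(w/2)$ is
one of $1$, $\chi$, $\rho$, $\rho\otimes\chi$. Consequently, for any number
field $F$, every nonzero $\Gal(\overline\Q/F)$-subquotient of $\iota(M)$ has
$w/2$ among its Hodge-Tate weights, at every embedding $F\to\Ql$.
\end{lemma}

\begin{proof}
Let $\tau$ be an irreducible constituent, of dimension $d$, and let $\mathbf G$
be the Zariski closure of the image of $\tau\oplus\rho\oplus\chi$. For
$g\in\mathbf G$ put
\[
P_g(X)=(X-1)\det\bigl(X-\chi(g)\rho(g)\bigr).
\]
The identity $P_g(\tau(g))^d=0$ holds for almost all Frobenius elements. By
Chebotarev's theorem it holds on all of $\mathbf G$.

Hence the kernel of $\rho\oplus\chi$ acts unipotently through $\tau$. It is a
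normal subgroup and $\tau$ is irreducible, so it acts trivially. Thus $\tau$ is
an algebraic representation of the image of $\mathbf G$ under $\rho\oplus\chi$.
Since $SO_3$ is connected, this image is the product of $SO_3$ and the image of
$\chi$. Restricting the identity to a maximal torus of $SO_3$ shows that the
weights of $\tau$ lie in $\{0,\pm1\}$. This proves the first assertion.

Each of the four representations has $0$ as a Hodge-Tate weight, and stays
irreducible on open subgroups. The second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
The Hodge type $(w,0)$ occurs in $M$, so by (H3) the Hodge-Tate weight $w$
occurs in $\iota(M)$. By Lemma~\ref{constituents}, $\iota(M)$ has a constituent
of dimension $3$. Hence $M\neq M_\cusp$, which is (1).

Suppose $H_\cusp$ is motivic. After specializing the cycle, which does not
change its cohomology class, we may assume that it is defined over a number
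field $F\subset\C$. The composition in Definition~\ref{motivic} then has a
Betti image $W\subset H$, with $W\otimes\C=H_\cusp$, and a de Rham image
$W_{dR}$ over $F$. Its $\ell$-adic image is $W\otimes\Q_\ell$, which is
therefore stable under $\Gal(\overline\Q/F)$. All three images are
$\HHH$-stable, because $H_\cusp$ is.

It follows that $\iota(M_\cusp)$ is a $\Gal(\overline\Q/F)$-subrepresentation of
$\iota(M)$. By (H3), the multiplicity of $a$ among its Hodge-Tate weights at
$\iota|_F$ is the multiplicity of $\pi$ in
\[
\gr^aW_{dR}\otimes_F\C\;\cong\;H_\cusp\cap H^{a,w-a}.
\]
So these weights are $0$ and $w$. This contradicts Lemma~\ref{constituents},
and proves (2).

Next suppose $H_\cusp=W\otimes\C$ for a subspace $W\subset H$. By (H1), $W$ is
a sub-Hodge structure of the image of $H^w(\bar Z;\Q)$. Polarizable Hodge
structures form a semisimple category, so $H^w(\bar Z;\Q)$ has an endomorphism
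$u$, as a Hodge structure, whose image maps onto $W$. The Hodge conjecture for
$\bar Z\times\bar Z$ says that $u$ is induced by an algebraic cycle. Then
$H_\cusp$ is motivic, contrary to (2). This proves (4).

Finally suppose that $\chi(-1)=1$ and that $\iota(H_\cusp)$ is Galois stable.
Then $\iota(M_\cusp)(w/2)$ is a Galois representation of dimension $2$. By
Lemma~\ref{constituents} each of its constituents is $1$ or $\chi$, so complex
conjugation has a single eigenvalue on $M_\cusp$. But by (H2) complex
conjugation exchanges the two Hodge components of $M_\cusp$, and so has both
eigenvalues $\pm1$. This contradiction completes the proof.
\end{proof}

\section{First Example}\label{first}

In this section we treat case (A).

\subsection{}\label{J.facts}
The space of cusp forms of weight $8$ for $Sp_8(\Z)$ is spanned by $J$
\cite{py}, which is the Ikeda lift of $\Delta$. With $L(s,\Delta)=\sum\tau(m)m^{-s}$,
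the standard and spinor $L$-functions of $J$ are \cite{ikeda,schmidt}
\begin{align}
L(s,J,\mathrm{std})&=\zeta(s)\prod_{j=4}^{7}L(s+j,\Delta),\label{std}\\
L(s,J,\mathrm{spin})&=L(s,\Sym^2\Delta)\prod_{j=4}^{7}L(s-j,\Delta)
\prod_{j=9}^{13}\zeta(s-j).\label{spin}
\end{align}
Thus if $\tau(p)=p^{11/2}(a_p+a_p^{-1})$, where $|a_p|=1$, the standard Satake
parameters of $J$ are
\begin{equation}\label{satakeJ}
t_p=\{1\}\cup a_p[4]\cup a_p^{-1}[4].
\end{equation}
We also use the fact that $J$ is a theta series of the lattice $E_8$ with
harmonic coefficients \cite[\S5.4]{cl}.

\begin{theorem}\label{thmA}
In case \textup{(A)}, the character of $\HHH$ given by the eigenvalues of $J$ is
deficient, with $\chi=1$.
\end{theorem}

The proof moves a cusp form with these eigenvalues to an orthogonal group in
eight variables. The following lemma will show that this group cannot be
split.

\begin{lemma}\label{singular}
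Let $U$ be the split quadratic space of dimension $8$, and let $Q\subset SO(U)$
be the stabilizer of a maximal isotropic subspace. Let $\eta$ be a character of
$Q(\Q_p)$. No irreducible cuspidal representation of $SO(U)(\A)$ has as its
$p$-component a subquotient of $I=\Ind_{Q(\Q_p)}^{SO(U_p)}\eta$.
\end{lemma}

\begin{proof}
The variety $Q\backslash SO(U)$ is one of the two families of maximal isotropic
subspaces. Fix a rational member $\Lambda$ of the \emph{other} family, and let
$N\cong\bigwedge^2\Lambda$ be the unipotent radical of its stabilizer. The
characters $\psi_B$ of $N(\Q)\backslash N(\A)$ are indexed by the rational
alternating forms $B$ on $\Lambda$. Let $B\neq0$, and let $R\subset\Lambda$ be
its radical. We compute the space $I_B$ of $(N(\Q_p),\psi_B)$-coinvariants of
$I$.

A member $\Lambda'$ of the first family meets $\Lambda$ in a subspace $D$ of
dimension $1$ or $3$. The group $N$ acts transitively on the $\Lambda'$ with a
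given $D$, with stabilizer $D\wedge\Lambda$. The inducing character is trivial
on unipotent elements. Hence the coinvariants of the compactly supported
sections over this orbit form a line if $B(D,\Lambda)=0$, and vanish otherwise.
The condition says that $D\subset R$, and this excludes $\dim D=3$.

By localization over the variety of lines $D\subset\Lambda$, it follows that
$I_B=0$ if $B$ is nondegenerate. If $B$ has rank $2$, it follows that $I_B$ is
the space of sections of a sheaf on $\mathbb P(R)(\Q_p)$ with one-dimensional
stalks.

Suppose $B$ has rank $2$. Let $X=\Hom(\Lambda/R,R)$, regarded as a unipotent
subgroup of a Levi factor $GL(\Lambda)$. The group $SL(\Lambda/R)\ltimes X$
fixes $B$, and fixes every point of $\mathbb P(R)$. So $X(\Q_p)$ acts on each
stalk by a character that is invariant under $SL(\Lambda/R)(\Q_p)$. Such a
character is trivial. Therefore $X(\Q_p)$ acts trivially on $I_B$. Since
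taking coinvariants is exact, both conclusions pass to subquotients of $I$.

Now suppose a cuspidal representation as in the statement exists. For some
$B\neq0$, the Fourier coefficient
\[
\varphi\longmapsto\varphi_B(1)
=\int_{N(\Q)\backslash N(\A)}\varphi(x)\psi_B(x)^{-1}\,dx
\]
is a nonzero functional on its smooth vectors. By the above, $B$ has rank $2$
and the functional is $X(\Q_p)$-invariant. It is also $X(\Q)$-invariant, and
$X(\Q)X(\Q_p)$ is dense in $X(\A)$, so it is $X(\A)$-invariant.

Let $N_R$ be the unipotent radical of the stabilizer of $R$ in $SO(U)$. It is
normalized by $N$. It is generated by $X$ and the subgroup
$R\wedge\Lambda\subset N$, on which $\psi_B$ is trivial. Hence the functional
is $N_R(\A)$-invariant. Averaging over $N_R(\Q)\backslash N_R(\A)$ expresses
$\varphi_B(1)$ as an integral of the constant term of $\varphi$ along $N_R$.
This constant term is zero, a contradiction.
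\end{proof}

\begin{lemma}\label{holomorphicA}
Let $\sigma$ be an irreducible cuspidal representation of $Sp_8(\A)$ with the
infinitesimal character of $E$. Suppose that every $\sigma_p$ is spherical,
with parameters \eqref{satakeJ}. Then $\sigma$ is generated by $J$ or by
$\bar J$.
\end{lemma}

\begin{proof}
The values $L(m,\Delta)$ for $5\leq m\leq8$ are nonzero, because $\Delta(iy)>0$
for $y>0$. So \eqref{std} has a pole at $s=1$. Removing finitely many Euler
factors does not affect this, since $p\notin t_p$. By (G2), we have
$\Theta_U(\sigma)\neq0$ for some $U$ of dimension $8$ with $\chi_U=1$.

Each $\sigma_p$ is also a local component of the representation generated by
$J$. As $J$ is a theta series of $E_8$, the representation $\sigma_p$ occurs
for the split space of dimension $8$. Since $8+8<20$, (L2) shows that $U_p$ is
split for every $p$. By Hilbert reciprocity the signature of $U$ is $(8,0)$,
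$(4,4)$, or $(0,8)$.

Suppose the signature is $(4,4)$, so that $U$ is split over $\Q$. Fix an odd
prime $p$. Since $p\notin t_p$, (L3) shows that $\sigma_p$ does not occur for
the split space of dimension $6$. By (G1), $\Theta_U(\sigma)$ is cuspidal. By
(L3), its $p$-component is spherical with parameters $a_p[4]\cup a_p^{-1}[4]$.

These are the parameters of a representation of $SO(U_p)$ induced from an
unramified character of the stabilizer of a maximal isotropic subspace. They
determine a spherical representation of $SO(U_p)$ up to the outer automorphism,
which exchanges the two families of such subspaces. So restriction of functions
to $SO(U)(\A)$ produces a cuspidal representation excluded by
Lemma~\ref{singular}.

Therefore $U$ is definite, and after replacing $\sigma$ by its complex
conjugate we may assume it is positive. By (L4), $\sigma_\infty$ is a lowest
weight module of weight $(k_1,\dots,k_4)$ with $k_4\geq4$. Its infinitesimal
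character is given by the decreasing nonnegative integers $k_i-i$, and that of
$E$ is $(7,6,5,4)$. Hence every $k_i$ is $8$. A lowest weight vector of level
one in $\sigma$ is then a holomorphic cusp form of weight $8$, and so is a
multiple of $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
A cuspidal representation contributing to $H_\cusp$ has the infinitesimal
character of $E$, by Wigner's lemma. By Lemma~\ref{holomorphicA}, the only ones
contributing to $M_\cusp$ are those generated by $J$ and $\bar J$. Their
archimedean components are discrete series, and each contributes one class.
These classes have types $(22,0)$ and $(0,22)$ \cite[Ch.~VI]{fc}. This is
condition (1) of Definition~\ref{deficient}.

By (H4) and (H2), the eigenvalues of Frobenius on $\iota(M)$ are inverse roots
of the Euler factor of \eqref{spin}, and have absolute value $p^{11}$. The
factors $L(s-j,\Delta)$ have no such roots. The remaining factors give
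$p^{11}\Ad_p(\Delta)$ and $p^{11}$. This is condition (2), with $f=\Delta$.
\end{proof}

\begin{remark}\label{periods}
One expects the Hodge structure generated by $J$ to be the symmetric square of
that of $\Delta$. If so, rationality of $H_\cusp$ would force the square of
the ratio of the even and odd periods of $\Delta$ to be rational. This ratio is
conjectured to be transcendental (cf.~\cite{kohnen}), but we know no proof even
that its square is irrational. Nothing in this remark is used in the proofs.
\end{remark}

\section{Second Example}\label{second}

We turn to case (B). Here we use two cuspidal representations of $SL_2$ that
differ only at infinity. Both have nonzero lifts to $O(V)$, but only one of the
lifts is cuspidal.

\subsection{}\label{setupB}
Let $V_1$ and $V_0$ be obtained from $V$ by removing one and two hyperbolic
planes. Then $V_1$ is isotropic of signature $(n-1,1)$, and $V_0$ is positive
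definite of dimension $n-2$. Put
\[
k=n/2+1,\qquad \chi=\chi_V .
\]
Thus $k\geq3$ and $\dim V=2k$. Since $\det V>0$, we have $\chi(-1)=(-1)^k$.

Choose a newform $f$ of weight $k$ without complex multiplication, of any level
and character. Its restriction to $SL_2(\A)$ determines a global $L$-packet.
Since $f$ is not dihedral, every member of the packet occurs in the space of
cusp forms \cite{ll}, and cuspidal representations of $SL_2(\A)$ have
multiplicity one \cite{ramakrishnan}. At infinity the packet consists of the
holomorphic and antiholomorphic discrete series $D_k^+$ and $D_k^-$.

Fix a positive rational number $t_0$ represented by $V_0$. Let
\[
\sigma^+=D_k^+\otimes\sigma_\fin
\]
be the member of the packet with a nonzero Whittaker coefficient for
$x\mapsto\psi(t_0x)$, and put $\sigma^-=D_k^-\otimes\sigma_\fin$.

\begin{theorem}\label{thmB}
The lift $\Pi=\Theta_V(\sigma^-)$ is nonzero and cuspidal, and the restriction
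$\pi_\fin$ of its finite part to $SO(V)(\A_\fin)$ is irreducible. If $K$ is neat
and $\pi_\fin^K\neq0$, then $\pi_\fin^K$ is deficient, with character $\chi$.
\end{theorem}

We begin with a standard nonvanishing criterion (cf.~\cite{ps}).

\begin{lemma}\label{nonzero}
Let $U$ be the sum of $U'$ and a hyperbolic plane, and let $\sigma$ be a
cuspidal representation of $SL_2(\A)$. Suppose $\sigma$ has a nonzero Whittaker
coefficient for $x\mapsto\psi(tx)$, where $t\neq0$ is represented by $U'$. Then
$\Theta_U(\sigma)\neq0$.
\end{lemma}

\begin{proof}
Realize $\omega$ on $\mathcal S(U'(\A))\otimes\mathcal S(\A^2)$, with $SL_2$
acting by the Weil representation $\omega'$ of $U'$ on the first factor and
linearly on the second. The stabilizer in $O(U)$ of an isotropic line has
unipotent radical $U'$. Choose $\lambda\in U'$ of norm $t$.

Unfold the theta kernel over the nonzero vectors of $\Q^2$; the zero vector
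contributes only to the constant term. This shows that the $\lambda$th Fourier
coefficient, at the identity, of the lift of $\xi\in\sigma$ by
$\phi_1\otimes\phi_2$ is
\[
\int_{N(\A)\backslash SL_2(\A)}
(\omega'(g)\phi_1)(\lambda)\,\overline{W_\xi(g)}\,\phi_2(eg)\,dg .
\]
Here $e=(0,1)$, the group $N$ is its stabilizer, and $W_\xi$ is the Whittaker
coefficient. The integral converges absolutely.

Choose $\phi_1$ and $\xi$ so that the first two factors are nonzero at $g=1$.
Since $g\mapsto eg$ is injective on $N(\A)\backslash SL_2(\A)$, the integral
pairs $\phi_2$ with a nonzero measure on $\A^2$. It is therefore nonzero for
some $\phi_2$.
\end{proof}

\begin{lemma}\label{two.lifts}
The lift $\Theta_V(\sigma^+)$ is not cuspidal. The lift
$\Pi=\Theta_V(\sigma^-)$ is nonzero, cuspidal, and irreducible.
\end{lemma}

\begin{proof}
By Lemma~\ref{nonzero} and the choice of $t_0$, we have
$\Theta_{V_1}(\sigma^+)\neq0$. The first assertion follows from (G1).

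The representation $\sigma^-$ has some nonzero Whittaker coefficient, and the
isotropic space $V_1$ represents every rational number. So $\Pi\neq0$ by
Lemma~\ref{nonzero}. Now $\mathcal H_j(\R^1)=0$ for $j>1$. Hence by (L5),
every representation of $SL_2(\R)$ that occurs for $V_1$ has a weight at least
$(n-2)/2-1\geq0$. All weights of $D_k^-$ are negative, so
$\Theta_{V_1}(\sigma^-)=0$. Now apply (G1).
\end{proof}

Next we describe the local components of $\Pi$.

\begin{lemma}\label{components}
Let $\mathfrak g$ be the Lie algebra of $SO(V)(\R)$.
\begin{enumerate}
\item For every $p$, the representation $\Pi_p\otimes\det$ does not occur for
$SL_2$, and $\Pi_p$ is irreducible under $SO(V)(\Q_p)$.
\item For almost all $p$, the standard Satake parameters of $\Pi_p$ are
$\chi(p)\Ad_p(f)\cup[n-1]$.
\item The representation $\Pi_\infty$ is irreducible under $SO(V)(\R)$. The
space $H^n(\mathfrak g,K_\infty;\Pi_\infty)$ has dimension $2$, with Hodge types
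$(n,0)$ and $(0,n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part of (1) is (L2). It implies $\Pi_p\not\cong\Pi_p\otimes\det$,
which gives the second part. Statement (2) is (L3).

For (3) we apply (L5). The infinitesimal character of $D_k^-$ is $k-1$. So
that of $\Pi_\infty$ is $(k-1,k-2,\dots,0)$, which is that of the trivial
representation. The weight of $D_k^-$ closest to $(n-2)/2$ is
$-k=(n-2)/2-n$. Hence $\Pi_\infty$ contains
\[
\mathcal H_0(\R^n)\otimes\mathcal H_n(\R^2)
\;\cong\;\textstyle\bigwedge^n\mathfrak p^+\oplus\bigwedge^n\mathfrak p^-
\]
as a representation of $K_\infty$, where $\mathfrak p^\pm$ are the holomorphic
and antiholomorphic tangent spaces.

Since $\Pi_\infty$ is unitary, it follows from \cite{vz} that its restriction to
the identity component contains the holomorphic and antiholomorphic discrete
series with this infinitesimal character. The group $O(n,2)$ has four
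components, and two of them preserve the holomorphic series. By Clifford theory
the restriction is exactly the sum of the two series. They are exchanged by
$SO(V)(\R)$, and each has one-dimensional cohomology, of type $(n,0)$ or
$(0,n)$.
\end{proof}

The main step is to see that no other cusp forms contribute.

\begin{lemma}\label{exhaust}
Let $\mathcal A$ be the space of cusp forms on $SO(V)$ that are
$\pi_\fin$-isotypic and have the infinitesimal character of the trivial
representation. Then restriction of functions is an isomorphism
$\Pi\to\mathcal A$.
\end{lemma}

\begin{proof}
Evaluation at the identity is nonzero on $\Pi$, and $\Pi$ is irreducible under
$SO(V)(\A)$ by Lemma~\ref{components}. So restriction embeds $\Pi$ in
$\mathcal A$.

Every cusp form $\varphi$ on $SO(V)$ extends to $O(V)$. Indeed, choose a
compact open subgroup $K'\subset O(V)(\A_\fin)$ whose intersection with
$SO(V)(\A_\fin)$ fixes $\varphi$. Put $\varphi(\gamma g\kappa)=\varphi(g)$ on
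$O(V)(\Q)\,SO(V)(\A)\,K'$, and extend by zero. The result is cuspidal, and has
trivial infinitesimal character if $\varphi$ does.

Hence $\mathcal A$ lies in the sum of the restrictions of those irreducible
cuspidal representations $\Pi'$ of $O(V)(\A)$ that have trivial infinitesimal
character and satisfy
\begin{equation}\label{uptodet}
\Pi'_p\cong\Pi_p\quad\text{or}\quad\Pi'_p\cong\Pi_p\otimes\det
\qquad\text{for each }p.
\end{equation}
For such a $\Pi'$, Lemma~\ref{components} gives
\[
L^S(s,\Pi')=L^S(s,\Ad f\otimes\chi)\prod_{|j|\leq k-2}\zeta^S(s+j).
\]
At $s=k-1\geq2$, the factor with $j=2-k$ has a pole, and the other factors are
absolutely convergent Euler products. So (G3) applies. We may twist $\Pi'$ by
$\varepsilon$, since this changes neither its restriction to $SO(V)(\A)$ nor
the truth of \eqref{uptodet}. We then have $\Pi'=\Theta_V(\sigma')$ for an
irreducible cuspidal representation $\sigma'$ of $SL_2(\A)$.

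Now each $\Pi'_p$ occurs for $SL_2$, so Lemma~\ref{components}(1) excludes the
second alternative in \eqref{uptodet}. By (L1), the finite part of $\sigma'$ is
$\sigma_\fin$. By (L5), the unitary representation $\sigma'_\infty$ has
infinitesimal character $k-1\geq2$, so it is $D_k^+$ or $D_k^-$. By multiplicity
one, $\sigma'$ is $\sigma^+$ or $\sigma^-$. Since $\Theta_V(\sigma')$ is
cuspidal, Lemma~\ref{two.lifts} forces $\sigma'=\sigma^-$. Thus $\Pi'=\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The assertions about $\Pi$ and $\pi_\fin$ are in Lemmas~\ref{two.lifts}
and~\ref{components}. By Wigner's lemma and Lemma~\ref{exhaust},
\[
M_\cusp\cong H^n(\mathfrak g,K_\infty;\Pi_\infty).
\]
So Lemma~\ref{components}(3) gives condition (1) of
Definition~\ref{deficient}.

By (H4) and Lemma~\ref{components}(2), the eigenvalues of Frobenius on
$\iota(M)(n/2)$ lie in the image under $\iota$ of
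$\chi(p)\Ad_p(f)\cup[n-1]$. By purity, the only element of $[n-1]$ that can
occur is $1$. This is condition (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{criterion} to the modules of Theorems~\ref{thmA}
and~\ref{thmB}. In case (B) we have $\pi_\fin^K\neq0$ for all sufficiently small
$K$, and $\chi(-1)=1$ exactly when $n\equiv2\pmod4$.
\end{proof}

\end{document}
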